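\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\St}{\mathbb{S}^{2}}
\newcommand{\rp}{\mathbb{R}P^{2}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The coloured Tverberg theorem for maps into a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $X_r$ be the join of three sets of $r$ points, and let $S$ be a closed surface. We say that $(X_r,S)$ has the \emph{$r$-fold Borsuk-Ulam property} if for every continuous map from $X_r$ to $S$ there are $r$ pairwise disjoint triangles of $X_r$ whose images have a common point. We prove that for every $r\geq 2$, this property holds if and only if $S$ is not the $2$-sphere. In particular, the topological B\'ar\'any-Larman conjecture is true in the plane for all $r$. It was previously known when $r$ or $r+1$ is prime. The proof uses no equivariant topology. We attach a switching class of tripartite graphs to each point of $S$, and we use matching theory to show that a counterexample would give rise to a double covering whose monodromy is impossible.
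\end{abstract}

\section{Introduction}\label{sec:intro}

In 1933, K.~Borsuk confirmed a conjecture of S.~Ulam by showing that every continuous map from $\mathbb{S}^n$ to $\R^n$ identifies a pair of antipodal points~\cite{Bo}. Two extensions of the case $n=2$ concern us here. One may replace the plane by another surface, and one may ask for more than two points with the same image.

The first extension is due to Gon\c{c}alves and Guaschi~\cite{GG}. Using surface braid groups, they decided, for every free involution $\tau$ of a closed surface $X$ and every closed surface $S$, whether each map $X\to S$ identifies some point $x$ with $\tau(x)$. If $X$ is the sphere $\St$, the answer is positive exactly when $S\neq\St$~\cite[Corollary~1, Theorem~2 and Proposition~4]{GG}.

The second extension leads to theorems of Tverberg type, for which we refer to the survey~\cite{BS}. Following a question of B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL}, B\'ar\'any and Larman~\cite{BL} conjectured that given $r$ points of each of $d+1$ colours in $\R^d$, one may form $r$ vertex-disjoint simplices, each with one vertex of every colour, that have a common point. The \emph{topological B\'ar\'any-Larman conjecture} asserts the same for an arbitrary continuous map to $\R^d$ of the join of the $d+1$ colour classes. For $r=2$ this join is a sphere, and as Lov\'asz observed (see~\cite{BL}), the statement follows from Borsuk's theorem.

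The affine conjecture in the plane was proved in~\cite{BL}. For continuous maps, \v{Z}ivaljevi\'c and Vre\'cica~\cite{ZV} obtained the conclusion for prime $r$ with $2r-1$ points of each colour. Blagojevi\'c, Matschke and Ziegler proved the topological conjecture when $r+1$ is prime~\cite{BMZ1}, and their extension to manifolds~\cite{BMZ2} covers null-homotopic maps into a surface for the same values of $r$. Recently, Sober\'on~\cite{So} settled the case where $r$ is prime. To our knowledge, the topological conjecture has remained open in the plane for all other values of $r$, the smallest being $8$, $9$, $14$ and $15$.

In this paper we solve the two-dimensional problem for all multiplicities and all targets. Throughout, $S$ is a compact, connected surface without boundary, $r\geq 2$, and $X_r=A*B*C$ is the join of three disjoint sets of $r$ points. Thus the $1$-skeleton of $X_r$ is the complete tripartite graph $K_{r,r,r}$, and every $3$-cycle spans a triangle. An \emph{$r$-fold point} of a map $f\colon X_r\to S$ is a point that lies in the images of $r$ pairwise disjoint triangles. The pair $(X_r,S)$ has the \emph{$r$-fold Borsuk-Ulam property} if every continuous map $X_r\to S$ has an $r$-fold point. Our main results are as follows.

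\begin{thm}\label{th:main}
For every $r\geq 2$, the pair $(X_r,S)$ has the $r$-fold Borsuk-Ulam property if and only if $S\neq\St$.
\end{thm}

The positive part of Theorem~\ref{th:main} comes from a homological criterion, which also applies to the sphere.

\begin{thm}\label{th:homol}
Let $f\colon X_r\to S$ be a continuous map for which $f_*\colon H_2(X_r;\Z_2)\to H_2(S;\Z_2)$ is zero. Then $f$ has an $r$-fold point.
\end{thm}

If the target is the plane, we obtain:

\begin{cor}\label{cor:plane}
The topological B\'ar\'any-Larman conjecture holds for $d=2$ and all $r$. Moreover, every drawing of $K_{r,r,r}$ in general position in the plane contains $r$ vertex-disjoint $3$-cycles that all have odd winding number about one point.
\end{cor}

Forgetting the colours yields a topological form of Birch's theorem on $3r$ points in the plane~\cite{Bi}. For maps into the plane, this statement was announced by Frick and Sober\'on~\cite{FS}, who later reported a gap in their general argument. They also give a separate proof for $r\leq 33$.

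\begin{cor}\label{cor:birch}
For every continuous map from the simplex with $3r$ vertices to $S$ or to $\R^2$, there are $r$ pairwise disjoint triangles whose images have a common point.
\end{cor}

The affine arguments of~\cite{Bi,BL} first find a centre point, and then group the given points into triangles around it. We keep this division into a topological and a combinatorial step. As in the work of Sch\"oneborn and Ziegler~\cite{SZ}, we retain only the winding numbers of the triangles. As in Gromov's work on topological overlap~\cite{Gr}, we regard these numbers as a family of cocycles parametrised by the target; see also~\cite{Ka} for a topological centre point theorem. Modulo~$2$, such a cocycle is a switching class of graphs in the sense of Seidel~\cite{Se}.

We call a point of $S$ \emph{light} if some graph in its class has no matching with $r$ edges. The light points carry a natural double covering. If there is no $r$-fold point, the monodromy of this covering forces the existence of points that are not light. This is not yet a contradiction, because there are parity obstructions to forming $r$ disjoint triangles with the prescribed colours. We therefore describe the obstructions that occur on the frontier of the light set, and show that their total contribution to the monodromy is zero.

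In Section~\ref{sec:gen}, we fix our terminology and translate the problem into the language of graphs. Section~\ref{sec:pack} contains the basic result on disjoint triangles, Proposition~\ref{prop:pack}. The light case is studied in Section~\ref{sec:light}, and the parity obstructions in Section~\ref{sec:crit}. In Section~\ref{sec:proofs}, we prove the results stated above.

\section{Generalities}\label{sec:gen}

The vertices of all our graphs are divided into three \emph{colours} $A$, $B$ and $C$, and $V$ denotes the vertex set of $X_r$. A \emph{pair} consists of two vertices of different colours, and a \emph{triple} consists of one vertex of each colour. Every edge is a pair. We write $|H|$ for the number of vertices of a graph $H$, and $\nu(H)$ for the largest number of edges in a matching of $H$. A graph is \emph{factor-critical} if the deletion of any one vertex leaves a graph with a perfect matching. A factor-critical graph with more than one vertex is not bipartite, so it contains all three colours.

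A set $T$ of vertices is an \emph{$n$-barrier} of $H$ if $H-T$ is the disjoint union of $|H|-2n+|T|$ factor-critical graphs, called the \emph{blocks}, and of a (possibly empty) graph with a perfect matching. In this case $|T|\leq n$, and every matching leaves a vertex uncovered in at least $|H|-2n$ blocks. So $\nu(H)\leq n$, and the vertices left uncovered by a matching with $n$ edges lie in distinct blocks. Besides the theorems of Hall and K\H{o}nig, we use the following part of the Gallai-Edmonds structure theorem~\cite[Theorem~3.2.1]{LP}: \emph{every graph $H$ has a $\nu(H)$-barrier.}

Let $G$ be a graph, some of whose edges are declared to be \emph{fixed}. To \emph{switch} at a vertex $v$ is to interchange edges and non-edges among the non-fixed pairs that contain $v$. Let $G^P$ be the result of switching at all vertices of a set $P$. The family $(G^P)_P$, together with the set of fixed edges, is called a \emph{state}, and $P$ is called a \emph{switching}. The complement of $P$, which gives the same graph, is the \emph{opposite} switching. Any member of the family may serve as the reference graph $G$. To \emph{fix} a pair is to add it as a fixed edge to all the graphs $G^P$. Note that an $n$-barrier $T$ remains an $n$-barrier if we switch at vertices of $T$.

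A triple is \emph{heavy} if it contains a fixed edge or an odd number of edges. This depends only on the state, and a heavy triple remains heavy when further pairs are fixed. An \emph{$n$-packing} is a family of $n$ disjoint heavy triples. A heavy triple contains an edge of every $G^P$, so if there is an $n$-packing then $\nu(G^P)\geq n$ for all $P$. If all three colours are present and no triple is heavy, then some $G^P$ has no edges, because the join of three non-empty sets is simply connected.

We now explain how states arise from maps. We call $f\colon X_r\to S$ \emph{generic} if it draws the $1$-skeleton in general position. This means that the edges are smoothly immersed, the vertices have distinct images that avoid the interiors of the edges, the edges leave each vertex in distinct directions, and the remaining multiple points are finitely many transverse double points, called \emph{crossings}. Let $\Gamma$ be the image of the $1$-skeleton. Then $S^\circ=S\setminus f(V)$ is divided into crossings, open \emph{arcs} of $\Gamma$, and \emph{regions} of $S\setminus\Gamma$. If $z\notin\Gamma$, the \emph{degree} of a triangle $\tau$ at $z$ is the image $w_z(\tau)$ of the fundamental class under
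\[
f_*\colon H_2(\tau,\partial\tau;\Z_2)\longrightarrow H_2(S,S\setminus\{z\};\Z_2)=\Z_2 .
\]
If $w_z(\tau)=1$ then $z\in f(\tau)$. When $z$ crosses an arc belonging to an edge $e$, the triangles whose degree changes are precisely those that contain $e$.

\begin{prop}\label{prop:gen}
Let $f\colon X_r\to S$ be a generic map that is zero on $H_2(X_r;\Z_2)$, and let $v_0\in V$. Then there exist double coverings $D_v\to S^\circ$ for $v\in V$, and graphs $G_\theta$ on $V$ for $z\in S^\circ$ and $\theta\in\prod_{v}D_v(z)$, with the following properties.
\begin{enumerate}[(a)]
\item The monodromy of $D_v$ along a loop is the mod~$2$ intersection number of this loop with the image of any edge path from $v_0$ to $v$.
\item For each $z$, the graphs $G_\theta$ form a state $s(z)$ whose fixed edges are the edges passing through $z$. Changing the coordinate $\theta_v$ switches at $v$.
\item If $z\notin\Gamma$, a triple $\tau$ is heavy in $s(z)$ if and only if $w_z(\tau)=1$.
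\item When $\theta$ moves continuously, $G_\theta$ is constant over a region, and it is altered exactly on the pair $e$ when $z$ crosses an arc belonging to $e$. Over a point of $\Gamma$, the graph $G_\theta$ is the union of the neighbouring graphs.
\end{enumerate}
\end{prop}

\begin{proof}
Every cycle of the $1$-skeleton bounds in $X_r$, so its image has even intersection number with every loop in $S^\circ$. The intersection number in~(a) is therefore independent of the edge path. It defines a homomorphism $\pi_1(S^\circ)\to\Z_2$, and hence a covering $D_v$.

Choose $z_0\notin\Gamma$ and $\theta_0$ over $z_0$. By hypothesis, the $2$-cochain $w_{z_0}$ vanishes on all $2$-cycles, so it is the coboundary of a $1$-cochain, that is, of a graph. Call this graph $G_{\theta_0}$. We define the other graphs over $z_0$ by switching, and we transport them along paths transverse to $\Gamma$ by the rule in~(d). Along a loop, the number of times that a pair $uv$ is altered is congruent to the sum of the monodromies of $D_u$ and $D_v$. So the result is independent of the path. The coboundary of $G_\theta$ changes in the same way as $w_z$, which gives~(c). Finally, the graphs near a point $z\in\Gamma$ differ exactly on the edges through $z$, and taking their union gives~(b) and~(d).
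\end{proof}

\section{Packings and matchings}\label{sec:pack}

Consider a state with reference graph $G$. To each vertex $x$ we attach two \emph{requests} $x^+$ and $x^-$. If $p$ has a different colour from $x$, we say that $x^+$ \emph{accepts} $p$ if $xp$ is an edge, and that $x^-$ accepts $p$ if $xp$ is an edge after switching at $x$. At least one of the two requests accepts $p$, and switching at $x$ interchanges them. If $\{x,p,q\}$ is a triple and $pq$ is not an edge, then this triple is heavy if and only if one request of $x$ accepts $p$ and the other accepts $q$.

Let $T$ be a set of vertices, and let $I$ be an independent set disjoint from $T$. An \emph{allocation} of $T$ in $I$ assigns distinct vertices of $I$ to the $2|T|$ requests of $T$, each request receiving a vertex that it accepts. We say that the request, and its owner, \emph{hold} this vertex. A vertex of $T$ is \emph{good} if the two vertices it holds have different colours, in which case it forms a heavy triple with them. Otherwise it is \emph{bad}; one colour is then \emph{doubled} and one is \emph{missing}.

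If $x$ is bad and $q\in I$ is an unheld vertex of the missing colour, we may \emph{offer} $q$ to $x$. This means that a request of $x$ that accepts $q$ takes $q$, and releases the vertex it held. Afterwards $x$ is good.

\begin{lem}\label{lem:alloc}
Consider an allocation of $T\subset C$ in an independent set $I\subset A\cup B$, and let $t=|T|$.
\begin{enumerate}[(a)]
\item Suppose that exactly $t$ vertices of each of $A$ and $B$ are held, that some vertex is bad, and that $q\in I$ is not held. Then there is an allocation without bad vertices that holds the same set of vertices, except that $q$ replaces a vertex of the same colour formerly held by a bad vertex.
\item If $|I\cap A|\geq t$, $|I\cap B|\geq t$ and $|I|>2t$, then $T\cup I$ contains a $t$-packing.
\item If $c$ holds $a,a'\in A$ and $c'$ holds $b,b'\in B$, then these six vertices span two disjoint edges in every $G^P$.
\end{enumerate}
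\end{lem}

\begin{proof}
Let $\alpha$ (resp.\ $\beta$) be the number of bad vertices whose doubled colour is $A$ (resp.\ $B$).

(a) Here $\alpha=\beta$. Offer $q$ to a bad vertex that misses its colour, offer the released vertex to a bad vertex of the other kind, and continue alternately.

(b) Choose the allocation so that $\alpha+\beta$ is least. If $\beta>0$, every vertex of $I\cap A$ is held, for otherwise it could be offered. Then $t\leq|I\cap A|=t+\alpha-\beta$, so $\alpha>0$, and for the same reason every vertex of $I\cap B$ is held. This contradicts $|I|>2t$. Hence $\beta=0$, and by symmetry $\alpha=0$.

(c) If $P$ does not separate $a$ from $a'$, then $c$ is adjacent in $G^P$ to one of them, and similarly for $c'$. This settles the case where $P$ separates neither $\{a,a'\}$ nor $\{b,b'\}$. If $P$ separates both, these four vertices span two disjoint edges. If it separates only $\{b,b'\}$, say, then $c$ is adjacent to one of $a,a'$, and the other is adjacent to $b$ or to $b'$.
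\end{proof}

The next result says that a large matching yields a large packing, unless the graph has a very particular form. We shall use it both near the images of the vertices and on the frontier of the light set.

\begin{prop}\label{prop:pack}
Let $H$ be a graph, possibly with fixed edges, whose colour classes have sizes $n_A\geq n$, $n_B\geq n$ and $n_C\geq n+1$. Let $T$ be an $n$-barrier of $H$. Suppose that $\nu(H^P)=n$ for all $P\subset T$, and that there is no $n$-packing. Then $n_A=n_B=n$, and after switching at suitable vertices of $T$:
\begin{enumerate}[(a)]
\item every vertex of $C\setminus T$ is isolated;
\item there is a matching $M$ of $H[A\cup B]$, with $n-|T\cap C|$ edges, such that the set $I$ of vertices of $A\cup B$ not covered by $M$ is independent, and $T\cap C$ has an allocation in $I$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h=|H|-2n+|T|$ be the number of blocks. A request accepts a block if it accepts one of its vertices. We first check Hall's condition for a set $\mathcal D$ of requests of $T$.

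Suppose that $\mathcal D$ contains at most one request of each vertex. After switching in $T$, we may write $\mathcal D=\{x^+\mid x\in T_0\}$. If $\mathcal D$ accepted fewer than $|T_0|$ blocks, deleting $T\setminus T_0$ would leave more than $h-|T_0|$ odd components. Every matching would then leave more than $|H|-2n$ vertices uncovered, contrary to the hypothesis. Next, suppose that some vertices have both requests in $\mathcal D$, and that they all have the same colour $Y$. Then $\mathcal D$ accepts every block that is not a single vertex of colour $Y$, and the number of such blocks is at least
\[
h-(n_Y-|T\cap Y|)\geq |T|+|T\cap Y|\geq|\mathcal D|.
\]
In the remaining case, $\mathcal D$ accepts all the blocks, and $h\geq n+|T|\geq 2|T|$.

Hence there is an allocation of $T$ in which the held vertices lie in distinct blocks. Choose one with as few bad vertices as possible. A block is \emph{free} if it contains no held vertex. In each free block choose a \emph{root}, of colour $C$ whenever possible. The vertices of $H-T$ that are neither held nor roots have a perfect matching $M_0$, which has $n-|T|$ edges. For a colour $Y$, let $\rho_Y$ be the number of roots of colour $Y$, let $\epsilon_Y$ be the number of edges of $M_0$ with no end of colour $Y$, and let $\mu_Y$ (resp.\ $\delta_Y$) be the number of bad vertices for which $Y$ is missing (resp.\ doubled). Counting the vertices of colour $Y$ gives
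\begin{equation}\label{eq:count}
\rho_Y=(n_Y-n)+\epsilon_Y+\mu_Y-\delta_Y .
\end{equation}

Suppose that no vertex is bad. Then $\rho_A\geq\epsilon_A$, $\rho_B\geq\epsilon_B$ and $\rho_C\geq\epsilon_C+1$. The roots of colours $A$ and $B$ are one-vertex blocks, and each edge of $M_0$ shares its component of $H-T$ with at most one root. So we may assign greedily to the edges of $M_0$ distinct roots of the third colour lying in other components. This gives $n-|T|$ heavy triples, and together with the triples of the good vertices they form an $n$-packing, a contradiction.

So there are bad vertices. If $\mu_Y>0$, no free block contains a vertex of colour $Y$, since such a vertex could be offered. Thus $\rho_Y=0$, and~\eqref{eq:count} gives $\delta_Y-\mu_Y=(n_Y-n)+\epsilon_Y\geq0$. Now $\sum_Y\delta_Y=\sum_Y\mu_Y$. It follows that $\delta_Y=\mu_Y$ for all $Y$, and that $n_Y=n$ and $\epsilon_Y=0$ whenever $\mu_Y>0$. In particular $\mu_C=\delta_C=0$, and therefore $\mu_A=\mu_B>0$. We conclude that $n_A=n_B=n$, that all bad vertices lie in $C$, with equally many of the two kinds, that $M_0$ lies in $A\cup B$, and that every free block is a single vertex of $C$. By~\eqref{eq:count}, there is at least one free block $\{c^*\}$.

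Each $x\in T\setminus C$ is good. After switching, we may suppose that $x^+$ holds a vertex $p_x\in A\cup B$ and that $x^-$ holds a vertex $c_x\in C$. We claim that $x^+$ accepts no free block $\{c^*\}$. If it did, let $x^+$ take $c^*$ in place of $p_x$. By Lemma~\ref{lem:alloc}(a), we may use $p_x$ to make all vertices of $T\cap C$ good, releasing a vertex of the colour of $p_x$. Offering this vertex to $x$ leaves no bad vertices, a contradiction.

Hence $x^-$ accepts $c^*$. Replacing $c_x$ by $c^*$ gives another allocation with the least number of bad vertices, in which the block of $c_x$ is free. By what we have proved, this block is $\{c_x\}$, and it is not accepted by $y^+$ for any $y\in T\setminus C$. Every vertex of $C\setminus T$ is a root or one of the $c_x$, so~(a) follows. For~(b), let $M$ consist of $M_0$ and the edges $xp_x$. Then $I$ is the set of vertices held by $T\cap C$.
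\end{proof}

\begin{cor}\label{cor:vertex}
Let $H$ be a graph whose colour classes have sizes $r-1$, $r$ and $r$. If there is no $(r-1)$-packing, then $\nu(H^P)\leq r-2$ for some $P$.
\end{cor}

\begin{proof}
Let $|A|=r-1$, and let $\tau_1,\dots,\tau_m$ be a packing of maximum size. The set $W_0$ of remaining vertices has colour classes of sizes $j$, $j+1$ and $j+1$, where $j\geq1$. The set $W_i=W_0\cup\tau_1\cup\dots\cup\tau_i$ contains no $(i+1)$-packing. We show by induction that some switching of $H[W_i]$ has $\nu\leq i$. This suffices, since $m\leq r-2$. It is true for $i=0$, as $W_0$ contains no heavy triple.

Suppose that it holds for some $i<m$. Let $n=i+2$, let $y$ be the vertex of $\tau_{i+1}$ of colour $B$, and let $W=W_{i+1}\setminus\{y\}$. Some switching of $H[W]$ has $\nu\leq n$, and we claim that one of them has $\nu\leq n-1$. If not, Proposition~\ref{prop:pack} applies to $W$, and provides $T$, $M$ and $I$. Let $t=|T\cap C|$. Then $I$ has $t$ vertices in each of $A$ and $B$, and the $n+1-t$ vertices of $(W\cap C)\setminus T$ are isolated in $W$. All but one of the latter, say $c^*$, form heavy triples with the $n-t$ edges of $M$. Switch at $y$, if necessary, so that $yc^*$ is not an edge or is fixed.

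If $I\cup\{y\}$ is independent, Lemma~\ref{lem:alloc}(b) gives $t$ further triples. Otherwise $y$ is adjacent to some $a\in I$, and $\{a,y,c^*\}$ is heavy. If $c$ holds $a$, then Lemma~\ref{lem:alloc}(b), applied to $(T\cap C)\setminus\{c\}$ and $I\setminus\{a\}$, gives $t-1$ further triples. In both cases $W_{i+1}$ contains an $n$-packing. This contradiction proves the claim.

By the claim, some switching of $H[W_{i+1}]$ has $\nu\leq n$. Since $W_{i+1}$ has more than $n$ vertices in each of $B$ and $C$, Proposition~\ref{prop:pack} shows that some switching has $\nu\leq n-1=i+1$.
\end{proof}

\section{The light case}\label{sec:light}

From now on, all states have vertex set $V$. A switching $P$ is \emph{light} if $\nu(G^P)\leq r-1$, and a state is light if it has a light switching. A light state has no $r$-packing. Two light switchings are \emph{equivalent} if they may be joined by a sequence of light switchings in which consecutive terms differ at one vertex.

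Let $E$ be a non-empty subset of $C$. A state is \emph{$E$-bounded} if some switching isolates all vertices of $E$, and the bipartite graph $L$ that it induces on $A\cup B$ satisfies $\nu(L)\leq|E|$. Such a switching is unique up to taking the opposite and up to changes in $C\setminus E$, so $L$ is well defined. We take it as the reference switching.

A \emph{scheme} consists of a matching $M$ of $L$ with $|E|$ edges, together with an allocation of $C\setminus E$ in the set $I$ of vertices of $A\cup B$ not covered by $M$. The set $I$ is independent because $M$ is a maximum matching, and it has $|C\setminus E|$ vertices in each of $A$ and $B$. An $E$-bounded state is \emph{$E$-critical} if it has a scheme. We use the same terms, with the colours permuted, for subsets $E$ of $A$ or of $B$.

\begin{lem}\label{lem:bounded}
An $E$-critical state is not light. An $E$-bounded state that is not $E$-critical has a light switching that isolates all vertices of $E$.
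\end{lem}

\begin{proof}
Let $T=C\setminus E$. In a scheme, the edges of $M$ form disjoint heavy triples with the vertices of $E$, and each good vertex gives a heavy triple. The bad vertices may be grouped in twos as in Lemma~\ref{lem:alloc}(c). Hence $\nu(G^P)\geq r$ for all $P$.

Now suppose that there is no scheme. If $\nu(L)<|E|$ then $\nu(G)\leq\nu(L)+|T|<r$. Otherwise, by K\H{o}nig's theorem, $L$ has a vertex cover $Y$ with $|Y|=|E|$. Let $R=(A\cup B)\setminus Y$, so that $|R|=|Y|+2|T|$. Join each vertex of $Y$ to its neighbours in $R$, and each request of $T$ to the vertices of $R$ that it accepts. A perfect matching of this bipartite graph would be a scheme, so some set $\mathcal D$ of requests and vertices of $Y$ has fewer than $|\mathcal D|$ neighbours.

The two requests of a vertex together accept all of $R$, so $\mathcal D$ does not contain both. After switching in $T$, we thus obtain a set $T_0\subset Y\cup T$ that has fewer than $|T_0|$ neighbours outside $Y\cup T$. But $Y\cup T$ is a vertex cover with $r$ elements, so a matching with $r$ edges would match each of them to a vertex outside $Y\cup T$. This switching is therefore light.
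\end{proof}

\begin{lem}\label{lem:cross}
Let $P$ be a light switching of a state $s$, and let $s'$ be obtained from $s$ by fixing a pair. Suppose that $s'$ has no $r$-packing. Then either $P$ is equivalent in $s$ to a switching that is light for $s'$, or $s'$ is $E$-critical for some $E$.
\end{lem}

\begin{proof}
We may suppose that the pair is $ab$, where $a\in A$ and $b\in B$, and that $G=G^P$. Let $H=G-a-b$. A light switching of $s$ is light for $s'$ provided that its restriction to $H$ has $\nu\leq r-2$. So we may assume that $\nu(H)=\nu(G)=r-1$.

Let $T$ be an $(r-1)$-barrier of $G$. A maximum matching leaves $a$ and $b$ uncovered, so they lie in distinct blocks, and $T$ is an $(r-1)$-barrier of $H$ as well. All switchings inside $T$ are light for $s$ and equivalent to $P$. If none of them is light for $s'$, then Proposition~\ref{prop:pack} applies to $H$ with $n=r-1$. Indeed, an $(r-1)$-packing of $H$ would leave a triple containing $ab$, and would give an $r$-packing of $s'$.

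Let $E=C\setminus T$, which is non-empty. After switching in $T$, the vertices of $E$ are isolated in $H$. None of them lies in the block of $a$ or of $b$, since what remains of these blocks in $H$ has a perfect matching. So they are isolated in $G+ab$. Further, $\nu(G-(T\cap C))\leq r-1-|T\cap C|=|E|-1$, because $T$ is a barrier. Hence $s'$ is $E$-bounded, and adding $ab$ to the matching of Proposition~\ref{prop:pack}(b) gives a scheme.
\end{proof}

\begin{prop}\label{prop:two}
The light switchings of a light state form exactly two equivalence classes, and opposite switchings lie in different classes. Two light switchings that differ only at vertices of one colour are equivalent.
\end{prop}

\begin{proof}
Let $P$ and $Q$ be light. Let $F$ be a tripartite graph containing $G^P$ that is maximal subject to $\nu(F)\leq r-1$, and fix the edges of $F$ one at a time. The switching $P$ stays light throughout, so none of the resulting states has an $r$-packing or is critical. By Lemma~\ref{lem:cross}, $Q$ is equivalent to a switching $Q'$ that is light for the final state. By maximality, $P$ and $Q'$ both give the graph $F$ in that state. So if a pair is not an edge of $F$, the symmetric difference $P\mathbin{\triangle}Q'$ contains both of its vertices or neither.

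Let $T$ be an $(r-1)$-barrier of $F$, and let $R$ contain one vertex of each block. Then $R$ is independent and $|R|\geq r+2$. In particular $R$ has at least two colours, so it is connected by non-adjacent pairs. If $p\notin T$, at least two vertices of $R$ differ in colour from $p$, and one of them is not in the same component of $F-T$ as $p$. Thus $V\setminus T$ is connected by non-adjacent pairs, and $Q'$ agrees outside $T$ with $P$ or with its opposite. Switching in $T$ preserves lightness, so $Q$ is equivalent to $P$ or to its opposite.

It remains to separate the two classes. Take a maximal packing of the original state, and let $Z$ be the set of remaining vertices. It has $j\geq1$ vertices of each colour and contains no heavy triple, so we may choose the reference graph so that $Z$ is independent. If $P$ is light then $\nu(G^P[Z])\leq j-1$. The graph $G^P[Z]$ consists of all pairs between $Z\cap P$ and $Z\setminus P$. By K\H{o}nig's theorem it has an independent set of at least $2j+1$ vertices. An independent set that meets both sides has only one colour, and so at most $j$ vertices. Therefore one of $Z\cap P$ and $Z\setminus P$ has at most $j-1$ elements.

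This divides the light switchings into two types, which are interchanged by taking the opposite. Switchings of different types agree on at most $2j-2$ vertices of $Z$. Switchings that differ only at vertices of one colour agree on at least $2j$ vertices of $Z$, and so have the same type. In particular, the type is constant on equivalence classes, and the proposition follows.
\end{proof}

\section{The critical case}\label{sec:crit}

A critical state need not have an $r$-packing, as the following example shows.

\begin{rem}
Let $r=3$, and denote the vertices by $a_i$, $b_i$ and $c_i$, where $0\leq i\leq2$. The graph with edges $a_0b_0$, $c_1a_1$, $c_1b_1$, $c_2a_1$ and $c_2b_2$ defines a $\{c_0\}$-critical state. A $3$-packing would have to contain $\{a_0,b_0,c_0\}$. But for $i,j,k\in\{1,2\}$, the triple $\{a_i,b_j,c_k\}$ is heavy if and only if $i+j+k$ is even, and no two such triples are disjoint.
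\end{rem}

In this section we show that critical states without an $r$-packing are rather rigid. We begin with the part of a scheme that is not covered by $M$ and $E$.

\begin{lem}\label{lem:core}
Let $T\subset C$ have $t$ elements, and let $I\subset A\cup B$ be an independent set with $t$ vertices in each of $A$ and $B$. Suppose that $T$ has an allocation in $I$, but that $T\cup I$ contains no $t$-packing.
\begin{enumerate}[(a)]
\item Given a request of $T$ and a vertex $q\in I$, the other $2t-1$ requests may be assigned distinct vertices of $I\setminus\{q\}$ that they accept.
\item Every pair in $T\cup I$ is disjoint from some $(t-1)$-packing of $T\cup I$.
\end{enumerate}
\end{lem}

\begin{proof}
For a set $\mathcal D$ of requests, let $N(\mathcal D)$ be the set of vertices of $I$ accepted by some member of $\mathcal D$. We claim that
\begin{equation}\label{eq:surplus}
|N(\mathcal D)|\geq|\mathcal D|+1\quad\text{whenever}\quad 0<|\mathcal D|<2t .
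\end{equation}
If not, the allocation maps some such $\mathcal D$ onto $N(\mathcal D)\neq I$. Then $\mathcal D$ contains at most one request of each vertex, and the other request of such a vertex accepts all of $I'=I\setminus N(\mathcal D)$. Let $T'$ be the set of vertices with no request in $\mathcal D$, and let $N(\mathcal D)$ have $j_A$ vertices in $A$ and $j_B$ in $B$. Then $T'$ is allocated in $I'$, and $I'$ has $|T'|+j_B$ vertices in $A$ and $|T'|+j_A$ in $B$. By Lemma~\ref{lem:alloc}(b), $T'\cup I'$ contains a $|T'|$-packing. The $j_A+j_B$ unused vertices of $I'$ have just the colours needed to make all vertices of $T\setminus T'$ good. This gives a $t$-packing, and the contradiction proves~\eqref{eq:surplus}.

Part~(a) follows from~\eqref{eq:surplus} and Hall's theorem. For a pair $\{c,q\}$ with $c\in T$, part~(b) follows from~(a) and Lemma~\ref{lem:alloc}(b), applied to $T\setminus\{c\}$ and $I\setminus\{q\}$.

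Now consider a pair $\{a,b\}\subset I$, and let $J=I\setminus\{a,b\}$. The function $d(\mathcal D)=|\mathcal D|-|N(\mathcal D)\cap J|$ is supermodular. By~\eqref{eq:surplus} it is at most $1$ on proper subsets, and it equals $1$ if $|\mathcal D|=2t-1$. Let $\mathcal D$ be minimal with $d(\mathcal D)=1$. Some $c_0\in T$ has exactly one request in $\mathcal D$: if $\mathcal D$ contains both requests of a vertex then $N(\mathcal D)=I$, and $|\mathcal D|=2t-1$ is odd. Suppose that a set $\mathcal D'$ of requests of $T\setminus\{c_0\}$ satisfies $d(\mathcal D')=1$. As $\mathcal D\cup\mathcal D'$ is a proper subset, we get $d(\mathcal D\cap\mathcal D')\geq1$, contradicting minimality. By Hall's theorem, $T\setminus\{c_0\}$ has an allocation in $J$.

Among all $c_0\in T$ and all allocations of $T\setminus\{c_0\}$ in $J$, choose one with the fewest bad vertices. If there are none, we are done, so suppose otherwise. The two kinds of bad vertex are equally numerous. Let $c_1$ hold $a_1,a_2\in A$, and let $c_2$ hold $b_1,b_2\in B$. By minimality, these six vertices contain no $2$-packing. On the other hand, each $b_j$ forms a heavy triple with $c_1$ and some $a_i$, and each $a_i$ forms a heavy triple with $c_2$ and some $b_j$. We may suppose that $\{a_1,b_1,c_1\}$ is heavy, and we then find in turn that $\{a_2,b_1,c_2\}$, $\{a_2,b_2,c_1\}$ and $\{a_1,b_2,c_2\}$ are heavy. So each pair $a_ib_j$ forms a heavy triple with $c_1$ or with $c_2$.

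Consequently, no triple $\{a_i,b_j,c_0\}$ is heavy, for otherwise we could use $c_0$ in place of $c_1$ or $c_2$ and reduce the number of bad vertices. This holds for all choices of $c_1$ and $c_2$. Hence one request of $c_0$, say $c_0^+$, accepts none of the vertices held by bad vertices, and $c_0^-$ accepts them all.

Since $T$ has an allocation in $I$, the request $c_0^+$ accepts some $p\in I$, and by symmetry we may take $p\in B$. If $p=b$, let $q=a$. Otherwise $p$ is held by a good vertex $c$; we then discard $c$, and let $q\in A$ be the other vertex that it held. By Lemma~\ref{lem:alloc}(a), we may use $q$ to make all bad vertices good, releasing a vertex $a^*\in A$ that was held by one of them. Then $\{a^*,p,c_0\}$ is heavy. If $p=b$, we obtain a $t$-packing of $T\cup I$. If $p\neq b$, we obtain an allocation of $T\setminus\{c\}$ in $J$ without bad vertices. Both conclusions are contradictions.
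\end{proof}

For the rest of this section, $s$ is an $E$-critical state without an $r$-packing, where $E\subset C$. Let $T=C\setminus E$ and $t=|T|$. For any scheme, the edges of $M$ form heavy triples with the vertices of $E$. So $T\neq\varnothing$, and Lemma~\ref{lem:core} applies to $T$ and $I$.

A vertex of $A\cup B$ is \emph{essential} if it is covered by every maximum matching of $L$, and \emph{inessential} otherwise. A pair is \emph{forbidden} if it is disjoint from some $(r-1)$-packing. Fixing a forbidden pair creates an $r$-packing; in particular, no forbidden pair is fixed in $s$. We shall need the following condition.
\begin{quote}
$(\ast)$ There exists $c_0\in T$ such that every maximum matching of $L$ has an edge that forms a heavy triple with $c_0$.
\end{quote}

\begin{lem}\label{lem:forbid}
If $a\in A$ and $b\in B$ are inessential, there is a scheme for which $a,b\in I$. Further, the following pairs are forbidden:
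\begin{enumerate}[(a)]
\item pairs each of whose vertices is inessential or belongs to $T$;
\item pairs $\{c,q\}$, where $c\in E$ and $q$ is essential;
\item pairs $\{c,q\}$, where $c\in E$ and $q$ is inessential, provided that $(\ast)$ holds.
\end{enumerate}
\end{lem}

\begin{proof}
Take a scheme, let $q\notin I$ be inessential, and let $M'$ be a maximum matching that does not cover $q$. The component of $M\mathbin{\triangle}M'$ containing $q$ is a path of even length, which ends at a vertex $q_1\in I$ of the same colour as $q$. Exchanging along this path gives a maximum matching whose uncovered set is $(I\setminus\{q_1\})\cup\{q\}$. Some request accepts $q$, so Lemma~\ref{lem:core}(a) makes this matching into a scheme. The part of $I$ of the other colour is unchanged, and the first assertion follows by doing this at most twice.

Part~(a) now follows from Lemma~\ref{lem:core}(b), on adding the triples formed by $M$ and $E$.

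For~(b), take a scheme, and let $qq'\in M$. Since $M\setminus\{qq'\}$ is a maximum matching of $L-q$, the set $I\cup\{q'\}$ is independent. By Lemma~\ref{lem:alloc}(b), $T\cup I\cup\{q'\}$ contains a $t$-packing. We add the triples formed by $M\setminus\{qq'\}$ and $E\setminus\{c\}$.

For~(c), take a scheme with $q\in I$, and a $(t-1)$-packing of $T\cup I$ disjoint from $\{c_0,q\}$. We add the heavy triple formed by $c_0$ and an edge of $M$, and the triples formed by the other edges of $M$ and $E\setminus\{c\}$.
\end{proof}

\begin{prop}\label{prop:persist}
Suppose that $(\ast)$ holds, and that the state $s'$ obtained from $s$ by fixing a pair has no $r$-packing. Then $s'$ is $E$-critical. Moreover, $(\ast)$ holds whenever some fixed edge of $s$ has an end in $C$.
\end{prop}

\begin{proof}
The new pair is not forbidden. By Lemma~\ref{lem:forbid}(b) and~(c) it does not meet $E$, so the vertices of $E$ remain isolated. If it lies in $A\cup B$, then one of its vertices is essential by Lemma~\ref{lem:forbid}(a), so $\nu(L)$ does not increase. Hence $s'$ is $E$-bounded, and a scheme for $s$ is a scheme for $s'$.

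If $c_0p$ is fixed in $s$ and $c_0\in C$, then $c_0\in T$, and $p$ is essential by Lemma~\ref{lem:forbid}(a). In any maximum matching, the edge that covers $p$ forms a heavy triple with $c_0$.
\end{proof}

\begin{prop}\label{prop:frontier}
Suppose that $s$ is obtained from a light state $s_0$ by fixing a pair $e$. Then $(\ast)$ holds. Moreover, $s$ is not $E'$-critical for any set $E'\neq E$, whatever the colour of $E'$.
\end{prop}

\begin{proof}
The state $s_0$ is $E$-bounded, and it has no scheme by Lemma~\ref{lem:bounded}. So every scheme of $s$ uses $e$, either as an edge of $M$, or as the pair formed by a vertex of $T$ and a vertex that it holds. The second possibility is excluded by Lemma~\ref{lem:forbid}(a). Thus $e\in M$ for every scheme, and by the first assertion of Lemma~\ref{lem:forbid}, both ends of $e$ are essential.

Suppose that a maximum matching $M'$ of $L$ does not contain $e$, and consider the component of $M\mathbin{\triangle}M'$ that contains $e$. If it were a path, its length would be even, and one end of $e$ would be inessential. So it is a cycle, and exchanging along it gives a scheme that does not use $e$, a contradiction. Hence the fixed edge $e$ belongs to every maximum matching of $L$, which implies~$(\ast)$.

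To finish, we show that $s_0$ and $e$ determine $E$. The colour of $E$ is the one absent from $e$. Since $s_0$ has no scheme, its graph on $A\cup B$ is $L$ with the edge $e$ removed, of which $M\setminus\{e\}$ is a maximum matching. A heavy triple of $s_0$ that meets $E$ contains an edge of this graph, so no packing of $s_0$ covers $E$. On the other hand, if $a$ is an end of $e$, then $I\cup\{a\}$ is independent in $s_0$. By Lemma~\ref{lem:alloc}(b), $T\cup I\cup\{a\}$ contains a $t$-packing, to which we may add the triples formed by $M\setminus\{e\}$ and any $|E|-1$ vertices of $E$. Thus $E$ is the set of vertices of its colour that are left uncovered by some $(r-1)$-packing of $s_0$.
\end{proof}

\section{The $r$-fold Borsuk-Ulam property}\label{sec:proofs}

We first treat generic maps.

\begin{prop}\label{prop:generic}
Let $f\colon X_r\to S$ be a generic map that is zero on $H_2(X_r;\Z_2)$. Then there are a point $z\notin\Gamma$ and $r$ pairwise disjoint triangles, all of which have degree $1$ at $z$.
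\end{prop}

\begin{proof}
Suppose not, and consider the states $s(z)$ of Proposition~\ref{prop:gen}, whose switchings we identify with the elements $\theta$ over $z$. No state $s(z)$ has an $r$-packing. For $z\notin\Gamma$ this is our assumption. If $z\in\Gamma$, each branch of $\Gamma$ through $z$ belongs to at most one triple of a given packing, and crossing this branch changes the degree of that triple only. So in one of the regions at $z$, all the triples of the packing have degree~$1$.

\medskip\noindent\emph{Step 1: the double covering.} Let $U$ be the set of points $z\in S^\circ$ for which $s(z)$ is light. It is a union of regions, arcs and crossings. When $\theta$ is moved slightly, the graph $G_\theta$ can only lose edges. Hence $U$ is open, and both lightness and equivalence of switchings persist near any given point. By Proposition~\ref{prop:two}, the equivalence classes of light switchings form a double covering $\mathcal T\to U$. Let $\omega\colon H_1(U;\Z_2)\to\Z_2$ be its monodromy.

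For a non-empty set $E$ of vertices of one colour, let $O_E$ (resp.\ $\Omega_E$) be the set of points whose state is $E$-bounded (resp.\ $E$-critical). The set $O_E$ is open, and $\Omega_E=O_E\setminus U$ by Lemma~\ref{lem:bounded}. Let $c\in E$ and $z\in U\cap O_E$. By the same lemma, there is a light $\theta$ over $z$ that isolates $E$ and has a prescribed coordinate $\theta_c$. Two such elements differ only at vertices of the colour of $E$, so they are equivalent by Proposition~\ref{prop:two}. These conditions persist under small motions of $\theta$, and therefore
\begin{equation}\label{eq:iso}
\mathcal T\cong D_c\quad\text{over $U\cap O_E$.}
\end{equation}

\medskip\noindent\emph{Step 2: the vertices.} For $v\in V$, take a small disc about $f(v)$ that meets only the edges at $v$, and let $\lambda_v$ be its boundary. As $\theta$ moves over the punctured disc, the graph $G_\theta-v$ does not change. It has no $(r-1)$-packing, since the remaining triple would contain $v$, and would be heavy on one of the arcs issuing from $f(v)$. By Corollary~\ref{cor:vertex}, we may choose $\theta$ with $\nu(G_\theta-v)\leq r-2$. Then $\theta$ stays light over the punctured disc, whatever the value of $\theta_v$, so the punctured disc lies in $U$.

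By Proposition~\ref{prop:gen}(a), going round $\lambda_v$ changes only the coordinate $\theta_v$ if $v\neq v_0$, and changes all the other coordinates if $v=v_0$. Hence $\omega(\lambda_v)=0$ for $v\neq v_0$, and $\omega(\lambda_{v_0})=1$.

The set $K=S^\circ\setminus U$ is thus a compact subpolyhedron of $S$, possibly empty. Let $N$ be a thin regular neighbourhood of $K$, taken with respect to a triangulation in which $\Gamma$ is a subcomplex. The curves $\partial N$ and $\lambda_v$ together bound a compact surface contained in $U$, so
\begin{equation}\label{eq:total}
\omega(\partial N)=1 .
\end{equation}

\medskip\noindent\emph{Step 3: the frontier of $K$.} Let $\Phi=K\cap\overline U$. It is a union of arcs and crossings. An arc of $\Phi$ is adjacent to a region of $U$, so by Lemma~\ref{lem:cross} and Proposition~\ref{prop:frontier} it lies in $\Omega_E$ for exactly one $E$, and its state satisfies~$(\ast)$. Its ends are crossings, and they lie in $\Omega_E$ by Proposition~\ref{prop:persist}. It follows that $\Phi\cap\Omega_E=\Phi\cap O_E$ is both open and closed in $\Phi$. So each component of $\Phi$ that contains an arc lies in exactly one of the sets $\Omega_E$, and is disjoint from the others.

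Any other component of $\Phi$ is a crossing with a punctured neighbourhood in $U$. It lies in some $\Omega_E$ by Lemma~\ref{lem:cross}. By~\eqref{eq:iso}, $\omega$ vanishes on a small circle about it.

Each component of $\partial N$ runs alongside one component of $\Phi$. Let $\gamma_E$ be the union of those that run alongside $\Phi\cap\Omega_E$. If $N$ is thin enough then $\gamma_E\subset U\cap O_E$, and by the above,
\begin{equation}\label{eq:sum}
\omega(\partial N)=\sum_E\omega(\gamma_E).
\end{equation}

\medskip\noindent\emph{Step 4: the monodromy along $\gamma_E$.} Suppose, say, that $E\subset C$, and let $c\in E$. Join $v_0$ to $c$ by an edge path all of whose edges have an end in $C$. By~\eqref{eq:iso} and Proposition~\ref{prop:gen}(a), $\omega(\gamma_E)$ is the mod~$2$ intersection number of $\gamma_E$ with the image of this path.

Let $e$ be one of its edges. The set $e\cap f^{-1}(K)$ is a finite disjoint union of closed intervals, possibly reduced to points, in the interior of $e$. The curve $f|_e$ meets $\partial N$ transversely, once just before and once just after each of these intervals, and nowhere else. Let $J$ be such an interval. The set $J\cap f^{-1}(\Omega_E)$ is open in $J$, because $O_E$ is open. It is closed by Proposition~\ref{prop:persist}, because $e$ has an end in $C$ and is fixed at every point of $f(J)$. So $f(J)$ is contained in $\Omega_E$ or is disjoint from it, and the two intersection points next to $J$ either both belong to $\gamma_E$ or both do not. Hence $f|_e$ meets $\gamma_E$ an even number of times.

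We conclude that $\omega(\gamma_E)=0$ for all $E$, which contradicts~\eqref{eq:total} and~\eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:homol}]
By compactness, the maps without an $r$-fold point form an open set in the uniform topology. If $f$ had no $r$-fold point, the same would therefore be true of some generic map close to $f$, and so homotopic to $f$. This contradicts Proposition~\ref{prop:generic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $S\neq\St$. Since $X_r$ is simply connected, any map $X_r\to S$ lifts to the universal covering of $S$. If $S\neq\rp$, this covering is contractible. If $S=\rp$, the projection $\St\to\rp$ is zero on $H_2(\St;\Z_2)$. In both cases Theorem~\ref{th:homol} applies.

Now regard $\St$ as the join of three sets of two points. Map $A$, $B$ and $C$ surjectively onto these three sets, and let $f\colon X_r\to\St$ be the resulting simplicial map. Given $z\in\St$, choose a vertex $u$ of the smallest face that contains $z$. Every triangle whose image contains $z$ has a vertex in $f^{-1}(u)$, and this set has at most $r-1$ elements. So $z$ is not an $r$-fold point.
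\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
A map $X_r\to\R^2\subset\St$ is null-homotopic, so the first statement follows from Theorem~\ref{th:homol}. For the second, extend the drawing to a map $X_r\to\R^2$ and apply Proposition~\ref{prop:generic}. The degree of a triangle at a point is the parity of the winding number of its boundary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:birch}]
Divide the vertices into three sets of $r$ elements. The restriction of the map to the corresponding subcomplex $X_r$ is null-homotopic, and the result follows from Theorem~\ref{th:homol}.
\end{proof}

\end{document}
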